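\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\uu}{\mathbf{u}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Non-displaceability of homologically essential Lagrangian tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that a Lagrangian torus with nonzero real homology class cannot be displaced from itself by a Hamiltonian diffeomorphism. The ambient space is any closed symplectic manifold, and nothing is assumed about the Maslov class or the existence of bounding chains. The same holds for products of compact Lie groups, odd-dimensional spheres and oriented surfaces, but not for arbitrary Lagrangians. As an application, the Hamiltonian orbit of such a torus is shown to be $C^1$-closed.
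\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A closed oriented Lagrangian $L\subset X$ with nonzero Euler characteristic has nonzero self-intersection, so it cannot be displaced. It is natural to ask when the weaker condition $[L]\ne0$ already prevents displacement by a Hamiltonian diffeomorphism. Albers~\cite{Albers} proved that it does for monotone Lagrangians. By the work of Fukaya--Oh--Ohta--Ono~\cite{FOOO}, it does whenever $L$ admits a bounding chain, possibly after a bulk deformation. This covers tori in four-manifolds, where the only obstruction group is $H^2(L)$ and $[L]\neq0$ means that $H^2(X)$ surjects onto it. For a torus of dimension $n\ge3$, the condition $[L]\ne0$ gives no such control of the obstruction classes of degree less than $n$. To our knowledge, the question has remained open for these tori.

In the present paper we answer it affirmatively in all dimensions. We also show by an example that some assumption on the topology of $L$ is necessary.

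The method comes from Tukachinsky~\cite{T}. There, the open-closed map is paired with closed forms on $X$, and its structure equation is used to kill obstruction classes in an induction on energy. That argument requires $H^j(X)\to H^j(L)$ to be onto for all $j<n$. We have only one closed form to work with, of degree $n$, and we use it on a different obstruction problem: removing from the $A_\infty$ algebra of $L$ all contributions of positive Maslov index. If they can be removed, $L$ is non-displaceable for degree reasons. Otherwise, the first obstruction is a non-constant polynomial $w$.

The structure equation does not exclude $w$ at leading order, because disks of smaller area and non-positive index enter the same equation. The new step is to show that a non-constant $w$ forces bounding chains to exist, provided one allows negative powers of the Novikov variable. The potentials of these bounding chains take infinitely many values. When $[L]\ne0$, the structure equation permits only one.

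\subsection{Setting}

\subsubsection{Basic notation}
Let $(X,\omega)$ be a closed symplectic manifold of dimension $2n>0$. Let $i:L\to X$ be a closed, connected, oriented, relatively spin Lagrangian submanifold. Homology and cohomology have real coefficients. We call $L$ \textbf{essential} if $[L]\ne0\in H_n(X)$, and \textbf{displaceable} if $\phi(L)\cap L=\emptyset$ for some Hamiltonian diffeomorphism $\phi$.

\subsubsection{Rings}
For a real vector space $W$, set
\[
\widehat W=\Big\{\sum_{l\ge0}T^{E_l}w_l\;\Big|\;w_l\in W,\ E_l\in\R,\ E_l\to\infty\Big\}.
\]
The exponents are called \textbf{energies}, and the least energy with a nonzero coefficient is the valuation $\nu$. The Novikov field is $\Lambda=\widehat\R$. Its elements with $\nu\ge0$ form the ring $\Lambda_0$, and those with $\nu>0$ form the ideal $\Lambda_+$.

\subsubsection{Topological assumption}\label{sssec:toruslike}
We call $L$ \textbf{torus-like} if it is formal over $\R$ and
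\[
H^*(L)\cong\textstyle\bigwedge V\otimes K
\]
as graded algebras. Here $V$ is concentrated in odd degrees, and $K$ is a Koszul algebra, generated in degree one, whose Koszul dual $K^!$ has center $\R$.

The main case is $K=\R$. Formality is then automatic, since $H^*(L)$ is free as a graded-commutative algebra. This case includes tori, compact connected Lie groups and odd-dimensional spheres. Oriented surfaces of genus $g\ge2$ are torus-like with $V=0$, because the algebra $\R\langle a_1,b_1,\ldots,a_g,b_g\rangle/(\sum[a_l,b_l])$ is Koszul and has trivial center~\cite{CBEG}. Products of torus-like manifolds are torus-like.

\subsubsection{Bounding chains}
Given a unital $A_\infty$ structure $\{\m_k\}_{k\ge0}$, a \textbf{bounding chain} with \textbf{potential} $c$ is an odd element $b$ such that $\sum_k\m_k(b^{\otimes k})$ converges to $c\cdot1$. In contrast with~\cite{FOOO,T}, we do not require $\nu(b)>0$.

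\subsection{Results}

\subsubsection{Non-displaceability}

\begin{thm}[Non-displaceability]\label{thm:A}
An essential torus-like Lagrangian is not displaceable. In particular, a displaceable Lagrangian torus in a closed symplectic manifold is null-homologous over $\R$.
\end{thm}

The proof occupies Section~\ref{sec:proof}. Holomorphic curves enter only through the known results collected in Proposition~\ref{prop:floer}.

\begin{rem}
Apply Theorem~\ref{thm:A} to the product of $L$ with a non-contractible circle in a two-torus of large area. It follows that $L$ is stably non-displaceable, that is, $L\times S^1$ is not displaceable in $X\times T^*S^1$. We do not prove the lower bound $\dim H^*(L)$ for the number of transverse intersection points.
\end{rem}

The assumption on $L$ cannot be dropped. It is not even enough that $L$ has a map of degree one to a torus.

\begin{prop}\label{prop:example}
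For each odd $n\ge3$, there is an essential displaceable Lagrangian in a symplectic torus $T^{2n}$ that is diffeomorphic to $T^n\#k(S^1\times S^{n-1})$ for some $k$.
\end{prop}

\subsubsection{Hamiltonian orbits}
The Lagrangian analog of the flux conjecture asks whether the Hamiltonian orbit of $L$ is $C^1$-closed. It fails for certain product tori in $\C^3$, by Chekanov's classification~\cite{Chekanov}. Ono~\cite{Ono} proved it for unobstructed Lagrangians with vanishing Maslov class. See~\cite{BCL} for recent work on Lagrangian flux. For essential tori, neither of Ono's assumptions is needed.

\begin{thm}[Closed orbits]\label{thm:B}
Let $L$ be an essential Lagrangian torus. Every Hamiltonian image of $L$ that is sufficiently $C^1$-close to $L$ is the graph of an exact one-form in a Weinstein neighborhood. Every Lagrangian that is a $C^1$-limit of Hamiltonian images of $L$ is itself a Hamiltonian image of $L$.
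\end{thm}

Theorem~\ref{thm:B} and Proposition~\ref{prop:example} are proved in Section~\ref{sec:applications}.

\subsection{Context}

\subsubsection{Related results}
The use of the open-closed map to control obstruction classes goes back to~\cite[Theorem 3.8.11]{FOOO}. Bulk deformations are used for this purpose in~\cite[Theorem 3.8.41]{FOOO}, and anti-symplectic involutions in~\cite{Solomon}, which treats Lagrangians whose cohomology is an exterior algebra. These results, like those of~\cite{T}, produce bounding chains of positive valuation. Theorem~\ref{thm:A} neither assumes nor produces such chains.

A different approach to possibly obstructed Lagrangians uses chains on loop spaces. It was proposed by Fukaya~\cite{Fukaya06}, and carried out in $\C^n$ by Irie~\cite{Irie} and recently by Li~\cite{Li1,Li2}. It restricts the Maslov class and the fundamental group of a displaceable Lagrangian. Theorem~\ref{thm:A} restricts its homology class.

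\subsubsection{Sources of the argument}
For bounding chains of positive valuation, the fact that $[L]\ne0$ determines the potential is due to Solomon--Tukachinsky~\cite[Corollary 4.2]{ST}, and is recalled in~\cite{T}. Proposition~\ref{prop:nopsi} extends it to the bounding chains constructed here. Proposition~\ref{prop:caseI} is a version of Fukaya's degree argument for aspherical Lagrangians~\cite{Fukaya06}. The description of $A_\infty$ deformations of an exterior algebra by a potential appears in~\cite{Seidel,Smith}, in situations without terms of non-positive index. The number $2s$ in Proposition~\ref{prop:normal} is similar in spirit to the invariant $\Psi$ of~\cite{STV}. The language of derivations is that of~\cite{KS}; see~\cite{Hong} for its use in Floer theory.

\section{Background}

Throughout Sections 2 and 3, $L$ is torus-like and $n$ is even. We reduce to even $n$ in Section~\ref{ssec:end}.

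\subsection{Operators}

Let $C$ be the de Rham complex of $L$ with coefficients in $\Lambda_0$, completed with respect to $\nu$. Write $\langle\,,\,\rangle$ for its Poincar\'e pairing.

\begin{prop}[\cite{FOOO,Fukaya10,AFOOO}]\label{prop:floer}
There exist $\hbar>0$, operators $\m_k:C^{\otimes k}\to C$ for $k\ge0$, and for each closed $n$-form $\eta$ on $X$ operators $\q_k:C^{\otimes k}\to C$, with the following properties.
\begin{enumerate}
\item\label{it:cyclic} The operators $\m_k+t\q_k$ form a gapped, $\Z/2$-graded $A_\infty$ structure over $\Lambda_0[t]/(t^2)$. It has strict unit $1$ and is cyclic with respect to $\langle\,,\,\rangle$.
\item\label{it:zero} Modulo $T^\hbar$, the structure $\m$ is that of the de Rham algebra, and $\q_0=\pm i^*\eta$.
\item\label{it:ham} If $L$ is displaceable, then for some $E\ge 0$ the endomorphism $T^E\cdot\mathrm{Id}$ of the diagonal $A_\infty$ bimodule of $(C,\m)$ is null-homotopic over $\Lambda_0$.
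\end{enumerate}
\end{prop}

The cyclic structure $\m$ is constructed in~\cite{Fukaya10}. The operators $\q_k$ are the derivative of its bulk deformation in the direction $\eta$; see~\cite[Section 3.8]{FOOO} and, for the cyclic version,~\cite{AFOOO}. Part~\eqref{it:ham} is the Hamiltonian invariance of the Floer bimodule~\cite[Theorem 5.3.1]{FOOO}, applied to a pair of disjoint Lagrangians. That theorem does not assume the existence of bounding chains. For continuation maps in the de Rham model, see~\cite[Section 15]{Fukaya17}.

For $k\ge1$, define
\[
\psi_k(\alpha_1,\ldots,\alpha_k):=\langle\q_{k-1}(\alpha_1,\ldots,\alpha_{k-1}),\alpha_k\rangle.
\]
Up to sign, this is the open-closed map $\p_k(\alpha_1,\ldots,\alpha_k)$ paired with $\eta$. We need the following of its properties; compare~\cite[Section 2.3]{T}.

\begin{lm}[Structure equation]\label{lm:psi}
The maps $\psi_k$ are cyclically invariant, with the Koszul signs of the shifted grading. For $k\ge1$,
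\begin{equation}\label{eq:structure}
\sum_{\sigma\in\Z/k\Z}\ \sum_{l=0}^k\pm\,\psi_{k-l+1}\big(\m_l(\alpha_{\sigma(1)},\ldots,\alpha_{\sigma(l)}),\alpha_{\sigma(l+1)},\ldots,\alpha_{\sigma(k)}\big)=0.
\end{equation}
For $k\ge2$, $\psi_k$ vanishes when one of its inputs is $1$. Finally, $\psi_1(1)\equiv\pm\int_Li^*\eta\pmod{T^\hbar}$.
\end{lm}

\begin{proof}
Cyclic invariance is the part of the cyclicity in Proposition~\ref{prop:floer}\eqref{it:cyclic} that is linear in $t$. Take the part of the $A_\infty$ relation for $\alpha_1,\ldots,\alpha_{k-1}$ that is linear in $t$, and pair it with $\alpha_k$. The terms with $\m$ inside $\q$ are the terms of~\eqref{eq:structure} in which $\alpha_k$ is not an input of $\m$. By cyclicity of $\m$, the terms with $\q$ inside $\m$ are the remaining ones. Unitality says that $\q_k$ vanishes when an input is $1$, and cyclic invariance gives the claim for $\psi_k$. The last statement follows from Proposition~\ref{prop:floer}\eqref{it:zero}.
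\end{proof}

For $k=0$, the structure equation has an additional term that counts holomorphic spheres. It is a constant, and we will not need its value.

\subsection{Coordinates}

\subsubsection{Derivations}
Write $H=H^*(L)$, and grade it by word length in the generators $V\oplus K^1$. We call this grading the \textbf{weight}. It agrees modulo $2$ with the cohomological degree. Let $N$ be the top weight. Choose a basis $\{e_a\}$ of $H$ with $e_0=1$ and $e_a$ of weight $|a|$.

Let $\cT$ be the free associative real algebra on variables $x_a$, graded by
\[
\deg x_a=|a|-1.
\]
We also assign to $x_a$ the weight $|a|$. Let $\Gamma\subset\cT$ be the subalgebra generated by the $x_a$ with $a\ne0$. All commutators are graded. Set
\[
\x=\sum_ax_a\otimes e_a=x_0+\x'\in\cT\otimes H.
\]
A derivation $f$ of $\cT$ is determined by $f(\x)$. The cup product defines the derivation $Q_0$ of degree $-1$ with $Q_0\x=\x^2$. Explicitly,
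\begin{equation}\label{eq:Q0}
Q_0x_0=x_0^2,\qquad Q_0|_\Gamma=[x_0,\,\cdot\,]+\partial,\qquad \partial\x'=(\x')^2.
\end{equation}
The dg algebra $(\Gamma,\partial)$ is the cobar construction of the coalgebra dual to $H$. Since $H$ is Koszul, its homology is concentrated in degree $0$, where it equals
\[
U=\Sym(V^*)\otimes K^!.
\]
By assumption, the center of $U$ is the ring $S=\Sym(V^*)$ of polynomial functions on the vector space $V$.

Let $\g=\bigoplus_j\g_j$ be the graded Lie algebra of derivations of $\cT$ that send every $x_a$ into $\Gamma$. Under the identification $\g\cong\Gamma\otimes H$ given by $f\mapsto F=f(\x)$, the operator $[Q_0,\,\cdot\,]$ becomes
\begin{equation}\label{eq:diff}
F\longmapsto\partial F-[\x',F].
\end{equation}
This is the normalized Hochschild complex of $H$, restricted to cochains with finitely many components. The unit cochain is the element $\uu\in\g_1$ with $\uu(x_0)=1$ and $\uu(\Gamma)=0$. It commutes with $\g$ and with $Q_0$.

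\subsubsection{Cyclic words}
Set $\Gamma_\natural=\Gamma/(\R+[\Gamma,\Gamma])$ and
\[
\cZ=\R x_0\oplus\Gamma_\natural\ \subset\ \cT/(\R+[\cT,\cT]).
\]
Every element of $\g$ maps $\cZ$ into $\Gamma_\natural$, and $\uu$ acts as zero. Since $x_0^2=\frac12[x_0,x_0]$, formula~\eqref{eq:Q0} shows that $Q_0$ acts as zero on $x_0$ and as $\partial$ on $\Gamma_\natural$. For $\psi\in\widehat\cZ$, denote by $\lambda(\psi)\in\Lambda$ the coefficient of $x_0$.

\subsubsection{Models}
A \textbf{deformation} is an odd derivation $Q\in Q_0+\widehat\g$ with $\nu(Q-Q_0)>0$ and $[Q,Q]=0$. Consider the following two properties of a deformation.
\begin{enumerate}
\item[(E)] There is an odd $\psi\in\widehat\cZ$ with $\nu(\psi)\ge0$, $Q\psi=0$ and $\lambda(\psi)\ne0$.
\item[(D)] There is an even $y\in\widehat\g$ with $[Q,y]=\uu$.
\end{enumerate}

\begin{lm}\label{lm:model}
There is a deformation that satisfies \textup{(E)} if $L$ is essential, and satisfies \textup{(D)} if $L$ is displaceable.
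\end{lm}

\begin{proof}
Transfer $\m$ to $H\otimes\Lambda_0$, as in~\cite[Section 5.4]{FOOO} and~\cite{Fukaya10}. We obtain a strictly unital $A_\infty$ structure together with a unital homotopy equivalence to $C$. Since $L$ is formal, a further unital $A_\infty$ isomorphism defined over $\R$ makes this structure equal to the cup product modulo $T^\hbar$.

If $L$ is essential, choose $\eta$ with $\int_Li^*\eta\ne0$ and pull the cyclic cocycle $\{\psi_k\}$ back to $H\otimes\Lambda_0$. Because the homotopy equivalence is unital, all the statements of Lemma~\ref{lm:psi} remain true.

If $L$ is displaceable, Proposition~\ref{prop:floer}\eqref{it:ham} holds for the transferred structure as well. The standard chain map from normalized Hochschild cochains to endomorphisms of the diagonal bimodule sends the unit to $\pm\mathrm{Id}$. For the unital real algebra $H$ it is a quasi-isomorphism, so its cone has a contraction that is homogeneous in the number of inputs. Extend this contraction $\Lambda_0$-linearly. The remaining part of the differential of the cone is divisible by $T^\hbar$, so the cone is still acyclic. Hence $T^E$ times the unit is the coboundary of a normalized cochain with coefficients in $\Lambda_0$.

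We now use the usual dictionary~\cite{KS}, with signs normalized so that the cup product corresponds to $Q_0$. The $A_\infty$ structure becomes the derivation $Q\x=\sum_k\m_k(\x^{\otimes k})$, and the Hochschild differential becomes $[Q,\,\cdot\,]$. The cyclic cochain becomes $\psi=\sum_{k\ge1}\frac1k\psi_k(\x^{\otimes k})$, and~\eqref{eq:structure} becomes $Q\psi=0$. The unit properties say that $x_0$ does not occur in the values of $Q-Q_0$, and occurs in $\psi$ only through the term $\pm\psi_1(1)x_0$.

So far, $Q$, $\psi$ and $T^Ey$ are formal power series in the $x_a$ with coefficients in $\Lambda_0$. Choose $0<\delta<\hbar/N$ and conjugate by the substitution $x_a\mapsto T^{\delta|a|}x_a$. This fixes $Q_0$, $\uu$ and $\lambda(\psi)$. It multiplies a word of weight $r$ in $\psi$ by $T^{\delta r}$, and a word of weight $r$ in the value of a derivation on $x_a$ by $T^{\delta(r-|a|)}$. There are finitely many words of each weight in $\Gamma$. Therefore, the series now lie in $\widehat\cZ$ and $\widehat\g$, and $\nu(Q-Q_0)\ge\hbar-\delta N>0$.
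\end{proof}

\subsection{Obstruction theory}

\subsubsection{Obstruction groups}

\begin{lm}\label{lm:HH}
The homology of $(\g,[Q_0,\,\cdot\,])$ vanishes in degrees greater than $1$. In degree $1$, sending $f$ to the image of $f(x_0)$ in $U$ gives an isomorphism onto $S$. It maps the class of $\uu$ to $1$.
\end{lm}

\begin{proof}
Filter the complex~\eqref{eq:diff} by the weight of the factor $H$. The filtration is finite, so the projection to $(U\otimes H,-[\x',\,\cdot\,])$ is a quasi-isomorphism. There, the summand with $H$-weight $r$ has degree $1-r$. The cycles of degree $1$ are the elements of $U$ that commute with its generators.
\end{proof}

\begin{lm}\label{lm:HC}
The homology of $(\cZ,Q_0)$ vanishes in degrees $j\ge N$.
\end{lm}

\begin{proof}
It suffices to consider $\Gamma_\natural$. Let $\Omega_\natural=\bigoplus_{a\ne0}\Gamma\,dx_a$ be the complex of noncommutative one-forms on $\Gamma$ modulo commutators. We have the map $d:\Gamma_\natural\to\Omega_\natural$. In the other direction, we have the contraction with the derivation $x_a\mapsto|a|x_a$. Both are chain maps, since $\partial$ preserves weight. Their composition multiplies a cyclic word by its weight, so it is invertible on $\Gamma_\natural$. Thus, the homology of $\Gamma_\natural$ injects into that of $\Omega_\natural$.

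Filter $\Omega_\natural$ by $|a|$. The associated graded complex has homology $\bigoplus_{a\neq 0} U\,dx_a$, which lies in degrees at most $N-1$.
\end{proof}

\subsubsection{Gauge equivalence}
Write a deformation as
\[
Q=Q_0+\sum_{E>0,\ \mu\in2\Z}T^EQ_{E,\mu},\qquad Q_{E,\mu}\in\g_{\mu-1}.
\]
We call the nonzero $Q_{E,\mu}$ the \textbf{terms} of $Q$, and $\mu$ the \textbf{index}. When $H$ is generated in degree one, the index is the Maslov index. There are finitely many terms below any given energy, so their energies generate a discrete monoid $G\subset\R_{\ge0}$. The equation $[Q,Q]=0$ reads
\begin{equation}\label{eq:MC}
[Q_0,Q_{E,\mu}]=-\frac12\sum_{\substack{E'+E''=E\\ \mu'+\mu''=\mu}}[Q_{E',\mu'},Q_{E'',\mu''}].
\end{equation}

For $E>0$, consider two \textbf{moves} of energy $E$:
\[
Q\longmapsto e^{\ad(T^Eg)}Q\quad(g\in\g\text{ even}),\qquad\qquad Q\longmapsto Q+cT^E\uu\quad(c\in\R).
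\]
The first changes $Q$ by $-T^E[Q_0,g]$ plus terms of higher energy. A \textbf{gauge equivalence} is a finite sequence of moves, or an infinite one whose energies tend to infinity.

\begin{lm}\label{lm:gauge}
A gauge equivalence takes deformations to deformations and preserves \textup{(E)} and \textup{(D)}.
\end{lm}

\begin{proof}
For the first move, replace $\psi$ by $e^{T^Eg}\psi$ and $y$ by $e^{\ad(T^Eg)}y$. The coefficient $\lambda(\psi)$ is unchanged because $g(\cZ)\subset\Gamma_\natural$, and $\uu$ is unchanged because it is central. For the second move, keep $\psi$ and $y$. If the energies tend to infinity, the resulting sequences converge.
\end{proof}

\section{Proof of the non-displaceability theorem}\label{sec:proof}

We show that no deformation satisfies both (E) and (D).

\subsection{Removing terms of positive index}

\begin{prop}\label{prop:normal}
Every deformation is gauge equivalent to one of the following two types.
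\begin{enumerate}[label=\textup{(\Roman*)}]
\item All terms satisfy $\mu\le0$.
\item There is $s>0$ such that all terms satisfy $E\ge s\mu$, and $Q_{2s,2}$ is a cycle whose class $w\in S$ is non-constant.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $E\in G$. Every move has energy in $G$, so all energies stay in $G$.

Suppose that all terms of energy less than $E$ have $\mu\le0$. For $\mu>0$, the right-hand side of~\eqref{eq:MC} vanishes, so $Q_{E,\mu}$ is a cycle. For $\mu>2$ it is a boundary by Lemma~\ref{lm:HH}, and we remove it by a move of energy $E$. If the class of $Q_{E,2}$ is a constant $c$, then $Q_{E,2}-c\uu$ is a boundary. In that case we remove $Q_{E,2}$ by two moves and continue. If this happens at every energy, the limit has type (I).

Otherwise, we reach an energy at which the class of the term of index $2$ is non-constant. Call this energy $2s$. All remaining terms of energy at most $2s$ satisfy $E\ge s\mu$. Let $E>2s$, and suppose that this inequality holds for all terms of lower energy. If $s\mu>E$, then the right-hand side of~\eqref{eq:MC} vanishes, because energy and index are additive. Moreover, $\mu>2$. So $Q_{E,\mu}$ is a boundary by Lemma~\ref{lm:HH}, and we remove it. The limit has type (II).
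\end{proof}

\begin{prop}\label{prop:caseI}
A deformation of type \textup{(I)} does not satisfy \textup{(D)}.
\end{prop}

\begin{proof}
Suppose $[Q,y]=\uu$. Let $y_+$ be the part of $y$ of degree at least $2$. Both $Q_0$ and all terms of $Q$ have degree at most $-1$, so only $y_+$ contributes to the part of $[Q,y]$ of positive degree. Hence $E:=\nu(y_+)\le0$. Let $T^Ey'$ be the leading term of $y_+$.

If $E=0$, then $[Q_0,y']=\uu$, contrary to Lemma~\ref{lm:HH}. If $E<0$, then $[Q_0,y']=0$, so $y'=[Q_0,z]$ by the same lemma. Replacing $y$ by $y-[Q,T^Ez]$ preserves the equation and increases $\nu(y_+)$. Every energy that arises in this way is the sum of an energy of the original $y$ and an element of $G$. Only finitely many such sums are negative. After finitely many steps we have $\nu(y_+)\ge0$, which we have seen to be impossible.
\end{proof}

\subsection{Existence of bounding chains}\label{ssec:exist}

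In this section and the next, $Q$ has type (II).

Call $f\in\widehat\cT$ \textbf{tame} if $f=\sum T^Ef_{E,j}$, with $\deg f_{E,j}=j$, and $E-sj$ is bounded below on the nonzero summands. Tame elements form an algebra, and $Q$ preserves it. Call $b=\sum b_ae_a$ \textbf{admissible} if
\[
b\in V+H^{odd}\otimes\Lambda_+.
\]

\begin{lm}\label{lm:conv}
Let $b$ be admissible and let $f$ be tame. Then the series
\[
\ev_b(f):=\sum T^{E-sj}f_{E,j}(b)
\]
converges in $\Lambda$. It still converges if, in each word, a bounded number of letters are assigned arbitrary values in $\Lambda_0$. The map $\ev_b$ is an algebra homomorphism that vanishes on commutators.
\end{lm}

\begin{proof}
Choose $0<\epsilon<s$ such that $\nu(b_a)\ge\epsilon\deg x_a$ for all $a$. If $E-sj\ge-B$ with $B\ge0$, then the summand with indices $(E,j)$ has valuation at least
\[
E-(s-\epsilon)j\ \ge\ \frac\epsilon sE-B.
\]
This tends to infinity. Each exceptional letter lowers the bound by at most $\epsilon N$. The target of $\ev_b$ is commutative, and the odd variables are sent to zero, so commutators are sent to zero.
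\end{proof}

In $\Lambda$, a series whose summands tend to zero can be rearranged freely. We use this without further comment.

Let $\{\n_k\}$ be the operations on $H\otimes\Lambda_0$ that correspond to the derivation
\[
Q_0+\sum T^{E-s\mu}Q_{E,\mu}.
\]
For each $k$, only finitely many indices contribute to $\n_k$. The coefficients lie in $\Lambda_0$ because $Q$ has type (II). By~\eqref{eq:MC}, the $\n_k$ form a strictly unital $A_\infty$ structure. For admissible $b$, set
\[
\n^b_k(\alpha_1,\ldots,\alpha_k)=\sum_{l_0,\ldots,l_k\ge0}\n_{k+l_0+\cdots+l_k}(b^{\otimes l_0},\alpha_1,b^{\otimes l_1},\ldots,\alpha_k,b^{\otimes l_k}).
\]
These sums converge, by Lemma~\ref{lm:conv} applied to $f=Qx_a$. They form another strictly unital $A_\infty$ structure over $\Lambda_0$. Since $Q_{E,\mu}x_a$ has degree $\deg x_a+\mu-1$, we have
\begin{equation}\label{eq:ev}
\n_0^b=\sum_aT^{s(\deg x_a-1)}\ev_b(Qx_a)\,e_a.
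\end{equation}

\begin{prop}\label{prop:exist}
For each $v\in V$ with $dw_v\ne0$, there is an admissible $b$ such that $\n^b_0=w(v)\cdot1$.
\end{prop}

\begin{proof}
Denote by $\bar\n_k$ the reduction of $\n_k^v$ modulo $\Lambda_+$. It comes from $Q_0$ and from the terms with $E=s\mu$, all of which have $\mu\ge2$. On inputs of weight one, a term of index $\mu$ has output of weight $2-\mu$. Also, $v^2=0$. So only $Q_{2s,2}$ contributes to $\bar\n_0$, and $\bar\n_0=w(v)\cdot1$. This holds for every $v\in V$, and differentiating in $v$ gives
\[
\bar\n_1(e)=dw_v(e)\cdot1,\qquad e\in V.
\]
Write $D=\bar\n_1$ and choose $e\in V$ with $De=1$. Since $\bar\n_0$ is a multiple of the unit, the $A_\infty$ relation with two inputs is the Leibniz rule for $D$ and $\bar\n_2$. Thus, $h=\pm\bar\n_2(e,\,\cdot\,)$ is an odd operator such that
\begin{equation}\label{eq:h}
Dh(\alpha)=\alpha\pm h(D\alpha)\qquad\text{for even }\alpha.
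\end{equation}

Choose $\epsilon>0$ such that $\n_k^v\equiv\bar\n_k\pmod{T^\epsilon}$ for $k=0,1$. We construct admissible elements $b_{(l)}\equiv v\pmod{T^\epsilon}$, for $l\ge1$, such that
\[
\n_0^{b_{(l)}}=w(v)\cdot1+T^{l\epsilon}o_l,\qquad o_l\in H^{even}\otimes\Lambda_0.
\]
Start with $b_{(1)}=v$. Given $b=b_{(l)}$, the identities $\n_1^b(\n_0^b)=0$ and $\n_1^b(1)=0$ imply $\n_1^b(o_l)=0$. Since $\n_1^b\equiv D\pmod{T^\epsilon}$, equation~\eqref{eq:h} gives
\[
\n_1^b(h(o_l))\equiv o_l\pmod{T^\epsilon}.
\]
Set $\xi=-T^{l\epsilon}h(o_l)$ and $b_{(l+1)}=b+\xi$. Then
\[
\n_0^{b_{(l+1)}}=\n_0^b+\n_1^b(\xi)+\sum_{k\ge2}\n_k^b(\xi^{\otimes k})\equiv w(v)\cdot1\pmod{T^{(l+1)\epsilon}}.
\]
The limit of the $b_{(l)}$ is the required element.
\end{proof}

\begin{rem}
By~\eqref{eq:ev}, the element $\sum_aT^{-s\deg x_a}b_ae_a$ is a bounding chain for $Q$ with potential $T^{2s}w(v)$. Its components of weight at least $3$ may have negative valuation. This is how a term of index $2$ can cancel an obstruction class of much smaller energy.
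\end{rem}

\subsection{The structure equation}

Because of these negative valuations, the open-closed map need not converge on the bounding chains just constructed. We first correct it by a boundary.

\begin{lm}\label{lm:tame}
If $Q$ satisfies \textup{(E)}, then $\psi$ can be chosen to have a tame representative $\lambda(\psi)x_0+f$ with $f\in\widehat\Gamma$.
\end{lm}

\begin{proof}
Write $\psi=\sum T^E\psi_{E,j}$ with $\deg\psi_{E,j}=j$. We arrange that all nonzero summands satisfy
\begin{equation}\label{eq:bound}
E\ge s(j-N).
\end{equation}
Use induction over the discrete monoid generated by $G$ and the energies of $\psi$. Suppose that~\eqref{eq:bound} holds at all energies less than $E$, and let $j$ satisfy $E<s(j-N)$. Since $E\ge0$, we have $j>N$. The equation $Q\psi=0$ gives
\[
Q_0\psi_{E,j}=-\sum_{E'>0,\ \mu}Q_{E',\mu}\,\psi_{E-E',\,j-\mu}.
\]
A nonzero summand on the right would imply
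\[
E=E'+(E-E')\ge s\mu+s(j-\mu-N)=s(j-N).
\]
So $\psi_{E,j}$ is a cycle. By Lemma~\ref{lm:HC}, it equals $Q_0\chi$ for some $\chi$ of degree $j+1$. Replace $\psi$ by $\psi-Q(T^E\chi)$. This removes $\psi_{E,j}$ and otherwise changes only summands of higher energy. It preserves $Q\psi=0$ and $\lambda(\psi)$.

Each energy requires finitely many such steps, so the process converges. Finally, lift each $\psi_{E,j}$ to a homogeneous element of $\R x_0\oplus\Gamma$.
\end{proof}

\begin{prop}\label{prop:nopsi}
A deformation of type \textup{(II)} does not satisfy \textup{(E)}.
\end{prop}

\begin{proof}
Suppose it does. Take $\tilde\psi=\lambda x_0+f$ as in Lemma~\ref{lm:tame}, with $\lambda\ne0$. The element $Q\tilde\psi$ is tame. By the structure equation, each of its homogeneous coefficients lies in $\R+[\cT,\cT]$. So, by Lemma~\ref{lm:conv}, there is $\kappa\in\Lambda$ such that
\[
\ev_b(Q\tilde\psi)=\kappa\qquad\text{for all admissible }b.
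\]

Let $v\in V$ satisfy $dw_v\ne0$, and take $b$ from Proposition~\ref{prop:exist}. By~\eqref{eq:ev},
\[
\ev_b(Qx_0)=T^{2s}w(v),\qquad\ev_b(Qx_a)=0\quad\text{for }a\ne0.
\]
Since $f$ involves only the $x_a$ with $a\ne0$, the Leibniz rule gives $\ev_b(Qf)=0$. Therefore,
\[
\lambda\,T^{2s}w(v)=\kappa.
\]
Thus, $w$ is constant on the set $\{dw\ne0\}$. This is impossible, since that set is open and non-empty.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{ssec:end}

Suppose that $L$ is torus-like, essential and displaceable. These properties persist when $L$ is multiplied by a non-contractible embedded circle in $T^2$, so we may assume that $n$ is even. Lemma~\ref{lm:model} gives a deformation that satisfies both (E) and (D). By Proposition~\ref{prop:normal} and Lemma~\ref{lm:gauge}, we may assume it has type (I) or type (II). Proposition~\ref{prop:caseI} excludes the first type and Proposition~\ref{prop:nopsi} excludes the second. \qed

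\section{Hamiltonian orbits and an example}\label{sec:applications}

\subsection{Proof of Theorem~\ref{thm:B}}

Let $L'$ be any essential Lagrangian torus. Choose a Weinstein neighborhood $T^n\times B$ of $L'$, where $B\subset H^1(T^n)$ is a ball centered at the origin, and set $L'_u=T^n\times\{u\}$. These tori are essential and pairwise disjoint. By Theorem~\ref{thm:A}, no two of them are Hamiltonian isotopic.

A Lagrangian that is $C^1$-close to $L'$ is the graph of a closed one-form $\alpha$ with values in $B$. The average $u=[\alpha]$ lies in $B$. Linear interpolation from $\alpha$ to $u$ is an exact Lagrangian isotopy, so the graph is Hamiltonian isotopic to $L'_u$.

For the first claim, take $L'=L$. If the graph of $\alpha$ is a Hamiltonian image of $L=L'_0$, then $[\alpha]=0$.

For the second claim, let $\phi_l(L)\to L'$ in $C^1$. Then $L'$ is an essential torus, and for large $l$ the Lagrangian $\phi_l(L)$ is Hamiltonian isotopic to $L'_{u_l}$, with $u_l\to0$. The tori $L'_{u_l}$ are Hamiltonian isotopic to one another. So the $u_l$ all coincide, and hence they vanish. \qed

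\subsection{Proof of Proposition~\ref{prop:example}}

The example combines three standard facts: the displaceability of suitable non-Lagrangian submanifolds, as in~\cite{LS}, the $h$-principle for Lagrangian immersions, and Lagrangian surgery.

Use coordinates $(q,p)$ on $T^*T^n$, with $q\in(\R/2\pi\Z)^n$. Let $Y$ be the graph of the one-form
\[
\cos q_n\,dq_1+\sin q_n\,dq_2.
\]
The Hamiltonian diffeomorphism $q_n\mapsto q_n+\pi$ displaces $Y$, so it displaces a neighborhood $W$ of $Y$. The inclusion of $Y$ is homotopic to the zero section. By the $C^0$-dense $h$-principle of Gromov and Lees~\cite{EM}, it is homotopic to a Lagrangian immersion with image in $W$. We may assume that the only self-intersections are transverse double points.

Since $n$ is odd, each double point can be removed inside $W$ by an orientable Lagrangian surgery~\cite{Polterovich}. The result is an embedded copy of $T^n\#k(S^1\times S^{n-1})$ in $W$ that is homologous to the zero section. Finally, cut off the displacing Hamiltonian outside a large disk bundle, and make the coordinates $p$ periodic with a sufficiently large period. \qed

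\end{document}
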